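\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{ilem}{Isometry Lemma}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\p}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OS}{\mathcal{O}_S}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\PrePer}{PrePer}

\title[A quadratic bound for cycles]{Cycles of rational functions over a number field: a bound quadratic in the number of bad places}
\author{Claude}
\date{Autonomous unpublished manuscript}

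\begin{document}

\begin{abstract}
Let $f$ be a rational function over a number field, with potentially good reduction outside a set of $s$ places that includes the archimedean ones. We show that if $f=\psi\circ\phi$ with $\deg\phi\geq2$, then $f$ has at most $\deg\phi+2400s^2$ rational periodic points. This improves a linear bound of Canci and Vishkautsan, both of whose coefficients are exponential in $s$. We also bound the number of rational preperiodic points by $\deg f+10^9s^2$. The coefficient of the degree is optimal in both bounds. Over global function fields, where a version of the first bound holds, the exponent of $s$ is optimal as well.
\end{abstract}

\maketitle

\section{Introduction}

The main result of this article is the following bound.

\begin{theorem}\label{thm:per}
Let $S$ be a set of $s$ places of a number field $K$, including every archimedean place. Let $\phi,\psi\colon\p_1\to\p_1$ be nonconstant rational maps over $K$, with $d_\phi=\deg\phi\geq2$. If $\psi\circ\phi$ has potentially good reduction outside $S$, then
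\[
|\Per(\psi\circ\phi,K)|\leq\max\{d_\phi+800s^2,\ 2400s^2\}\leq d_\phi+2400s^2 .
\]
\end{theorem}

Canci and Vishkautsan \cite[Theorem 1]{CV} assume that both $\phi$ and $\psi$ have good reduction outside $S$. They obtain the bound $\kappa d_\phi+\lambda$, with $\kappa=3\cdot2^{16s}+13$ and $\lambda>\exp(30^{15}s)$. Theorem~\ref{thm:per} replaces $\kappa$ by $1$ and $\lambda$ by $2400s^2$. The value $\kappa=1$ cannot be lowered, because $x+(x-1)\cdots(x-d)$ has good reduction at every prime and fixes $d+1$ points of $\p_1(\QQ)$.

We write $\Per(f,K)$ for the set of points of $\p_1(K)$ fixed by some iterate of $f$, and $\PrePer(f,K)$ for the set of those with finite forward orbit. For a place $v$, let $\CC_v$ be the completion of an algebraic closure of $K_v$. If $v$ is finite, a map over $\CC_v$ has \emph{good reduction} if it is given by two forms with integral coefficients whose reductions have no common zero in $\p_1$. A map over $K$ has \emph{potentially good reduction} at $v$ if it is conjugate over $\CC_v$ to such a map.

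When $\deg f\geq2$, the set $\PrePer(f,K)$ is finite by Northcott's theorem \cite{N}. Morton and Silverman \cite{MS1} conjectured that its size is bounded in terms of $\deg f$ and $[K:\QQ]$. In Theorem~\ref{thm:per} the degree of $\psi$ is unrestricted, and we shall see that a dependence on $s$ is then unavoidable. The uniformity in $\psi$ has the following consequence, which sharpens \cite[Corollary 2]{CV}.

\begin{corollary}\label{cor:semigroup}
Let $K,S,s$ be as in Theorem~\ref{thm:per}. Let $\phi_1,\dots,\phi_n$ be rational maps over $K$ of degree at least $2$, not necessarily distinct, with good reduction outside $S$. Then
\[
|\Per(\phi_1\circ\cdots\circ\phi_n,K)|\leq\min_i\deg\phi_i+2400s^2 .
\]
\end{corollary}

The problem of counting preperiodic points is also raised in \cite{CV}. For these we obtain a bound of the same shape.

\begin{theorem}\label{thm:preper}
Let $K,S,s$ be as in Theorem~\ref{thm:per}, and let $f$ be a rational map over $K$ of degree $d\geq2$ with potentially good reduction outside $S$. Then
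\[
|\PrePer(f,K)|\leq d+10^9s^2 .
\]
\end{theorem}

The length of a single cycle was bounded in terms of $s$ by Morton and Silverman \cite{MS1}, and that of a single finite orbit by Canci \cite{C}. Troncoso \cite{T} gave a bound for $|\PrePer(f,K)|$ that is exponential in $s$. Canci, Troncoso and Vishkautsan \cite{CTV} gave one that is quadratic in $d$, and linear in $d$ if there is a rational cycle of length at least $2$. Their coefficients, like those of \cite{CV}, come from counting solutions of unit equations and are exponential in $s$.

A second line of work uses potential theory. For polynomials over a given field, Benedetto \cite{B} proved a bound of order $s\log s$, with a coefficient of order $d^2/\log d$. Yap \cite{Y} proved $|\PrePer(f,K)|\leq c(d)\,s\log s$ for all rational maps (and $s\geq2$), with an ineffective constant $c(d)$. For fixed $d$ and large $s$, these two bounds are smaller than that of Theorem~\ref{thm:preper}. They do not provide linear dependence on $d$, and they give no bound independent of $\psi$ in the setting of Theorem~\ref{thm:per}.

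It was observed in \cite{CV} that, at a place $v$ of good reduction, $\phi$ preserves the chordal distance $\rho_v$ between periodic points of $\psi\circ\phi$. The Four-Point Lemma of \cite{CV} exploits this for the distances to four chosen points. We use all the distances at once, by means of the next statement, which involves no iteration.

\begin{ilem}
Let $K,S,s$ be as in Theorem~\ref{thm:per}, and let $\phi$ be a rational map over $K$ of degree $d\geq2$ with good reduction outside $S$. Let $X\subset\p_1(K)$ satisfy
\[
\rho_v(\phi(P),\phi(Q))=\rho_v(P,Q)\qquad\text{for all }P,Q\in X\text{ and }v\notin S .
\]
Then either $|X|\leq2400s^2$, or $\phi$ agrees with a map of degree $1$ at all but at most $800s^2-2$ points of $X$. In the second case $|X|<d+800s^2$.
\end{ilem}

The proof compares two estimates for the amount of congruence, outside $S$, among $N$ points of total height $H$. A positivity argument shows that it is $\gg NH/s$ once $N/s^2$ is large. A nonzero interpolation determinant on the graph of $\phi$ shows that it is $\ll(\sqrt N+s)H$. So all large interpolation determinants vanish, and this forces the alternative in the lemma.

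The positivity argument is modelled on the solution of Erd\H{o}s Problem 126, which was found by a language model and released as a Lean proof in September 2026 (see \cite{E126}, and \cite{D} for another use of it). That solution shows that the pairwise sums of $n$ positive integers have $\gg\sqrt n$ distinct prime factors, where Erd\H{o}s and Tur\'an \cite{ET} had $\gg\log n$. The idea of testing the positive kernels attached to the primes against sign vectors adapted to one prime comes from there. Lemma~\ref{lem:pos} is a form of Onsager's inequality \cite{O}, and Lemma~\ref{lem:bal} uses the conformal barycentre (cf.\ \cite{DE}). Our determinants are in the tradition of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}; related ones were used in dynamics by Baker \cite{Ba}.

Is $s^2$ the correct order of growth? Over number fields we leave this open. The examples in Section~\ref{sec:ex} show that, already over $\QQ$, it cannot be replaced by $o(s\log s)$ in either theorem. They also show that any smaller exponent in Theorem~\ref{thm:per} would improve the exponent $1/2$ above. The bound $d_\phi+O(s\log s)$ would give the optimal order $n/\log n$ in the Erd\H{o}s--Tur\'an problem, which to our knowledge is open. Over function fields we can answer the question.

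\begin{theorem}\label{thm:ff}
Theorem~\ref{thm:per} holds for a global function field $K$ and a set $S$ of $s\geq1$ places, provided that some four points of $\Per(\psi\circ\phi,K)$ have nonconstant cross-ratio. For every odd prime power $q\geq5$ there is an example over $\FF_q(t)$ satisfying these hypotheses, with $d_\phi=2$, $s=q+1$, and at least $s(s-2)/2$ periodic points.
\end{theorem}

\section{Properties of the chordal distance}\label{sec:chordal}

For each place $v$ of $K$, let $|\cdot|_v$ be the absolute value on $\CC_v$ extending the usual real or $p$-adic one on $\QQ$, and let $n_v=[K_v:\QQ_v]/[K:\QQ]$. Put $\eps_v=n_v$ if $v$ is archimedean and $\eps_v=0$ otherwise, so that $\sum_v\eps_v=1$. Give $\CC_v^2$ the Euclidean norm if $v$ is archimedean, and the maximum norm otherwise. We use the same letter for a point of $\p_1$ and for a vector of coordinates. With $x\wedge y=x_0y_1-x_1y_0$, the chordal distance is
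\[
\rho_v(P,Q)=\frac{|P\wedge Q|_v}{\|P\|_v\|Q\|_v}\leq1 .
\]
For finite $v$ this is an ultrametric, equal to $1$ exactly when the two points have different reductions. For archimedean $v$ we identify $\p_1(\CC)$ with the unit sphere of $\RR^3$, sending a unit vector $u\in\CC^2$ to $(u^*A_ku)_{k=1,2,3}$, where the $A_k$ are the Pauli matrices. If $P,Q$ correspond to $p,q$, then
\begin{equation}\label{eq:sphere}
\rho_v(P,Q)^2=\tfrac12(1-\langle p,q\rangle).
\end{equation}

We need to choose coordinates independently at different places. A \emph{frame} is a family $g=(g_v)$ with $g_v\in\SL_2(\CC_v)$ and $g_v=1$ for almost all $v$. Note that every automorphism of $\p_1$ over $\CC_v$ is represented in $\SL_2(\CC_v)$. Given a frame and points $P,Q\in\p_1(K)$, written with coordinates in $K$, put
\begin{gather*}
\delta_v(P,Q)=-n_v\log\rho_v(g_vP,g_vQ)\geq0,\qquad \eta(P,Q)=\sum_{v\notin S}\delta_v(P,Q),\\
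h(P)=\sum_vn_v\log\|g_vP\|_v .
\end{gather*}
Since $g_vP\wedge g_vQ=P\wedge Q$, the product formula gives
\begin{equation}\label{eq:pf}
\sum_v\delta_v(P,Q)=h(P)+h(Q)\qquad(P\neq Q).
\end{equation}
In particular $\eta(P,Q)$ and every $\delta_v(P,Q)$ are at most $h(P)+h(Q)$. For a set $Z=\{P_1,\dots,P_N\}$ of $N$ points of $\p_1(K)$, define
\begin{align*}
E_v(Z)&=\sum_{i<j}\delta_v(P_i,P_j),& G(Z)&=\sum_{v\notin S}E_v(Z),\\
h(Z)&=\sum_ih(P_i),& H(Z)&=\sum_i|h(P_i)|.
\end{align*}
Then \eqref{eq:pf} yields
\begin{equation}\label{eq:total}
\sum_vE_v(Z)=(N-1)h(Z).
\end{equation}
Changing the frame at the places of $S$ does not affect $\eta$ or $G$.

\begin{lemma}\label{lem:height}
For every frame, $h(Z)\geq(1-2/N)H(Z)\geq0$ if $N\geq2$, and $H(Z)\geq N/6$ if $N\geq40$.
\end{lemma}

\begin{proof}
If $h(P_i)<0$, then $h(P_j)\geq|h(P_i)|$ for all $j\neq i$ by \eqref{eq:pf}. In that case $|h(P_i)|\leq H(Z)/N$ and $h(Z)=H(Z)-2|h(P_i)|$. This proves the first claim.

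Let $v$ be archimedean and let $p_i$ correspond to $g_vP_i$. By \eqref{eq:sphere}, $\delta_v(P_i,P_j)\geq\frac12n_v(\log2+\langle p_i,p_j\rangle)$. Moreover $\sum_{i<j}\langle p_i,p_j\rangle\geq-N/2$. Summing over the archimedean places and using \eqref{eq:total}, we get $h(Z)\geq\frac N4\bigl(\log2-\frac1{N-1}\bigr)$. This is at least $N/6$ for $N\geq40$.
\end{proof}

Quantities computed in a second frame $g'$ carry a prime. We call the pair $(g,g')$ \emph{adapted} to a nonconstant map $\phi$ if $g'_v\circ\phi\circ g_v^{-1}$ has good reduction for every $v\notin S$. This places no condition on the components in $S$. The case $k=1$ of the next lemma is \cite[Proposition 5.2]{MS2}.

\begin{lemma}\label{lem:fibre}
Let $(g,g')$ be adapted to $\phi$, and let $Q_1,\dots,Q_k\in\p_1(K)$ be distinct points with the same image $R$ under $\phi$. For all $P\in\p_1(K)$ and $v\notin S$,
\[
\sum_{i=1}^k\delta_v(P,Q_i)\leq\delta'_v(\phi(P),R).
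\]
\end{lemma}

\begin{proof}
Work in the coordinates given by $g_v$ and $g'_v$, and represent all points by vectors of norm $1$. Let $\Phi$ be a pair of forms exhibiting the good reduction, so that $\|\Phi(P)\|_v=1$. The form $\Phi(x)\wedge R$ has integral coefficients and vanishes at each $Q_i$. By Gauss's lemma it equals $\prod_i(x\wedge Q_i)$ times a form with integral coefficients. Now evaluate at $x=P$.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\phi,\psi$ be as in Theorem~\ref{thm:per}. There are frames $g,g'$ such that $(g,g')$ is adapted to $\phi$ and $(g',g)$ is adapted to $\psi$.
\end{lemma}

\begin{proof}
At almost all places both maps have good reduction, and we take $g_v=g'_v=1$. At any other $v\notin S$, choose $g_v$ so that $g_v\circ\psi\circ\phi\circ g_v^{-1}$ has good reduction, and write $\phi\circ g_v^{-1}=[F_0:F_1]$. Scale $F_0$ to be integral with one coefficient equal to $1$. Subtract a multiple of $F_0$ from $F_1$ to remove the corresponding coefficient, and scale the result to be integral with nonzero reduction. These operations define $g'_v$. They give a lift $\Phi$ of $g'_v\circ\phi\circ g_v^{-1}$ whose reduction $\tilde\Phi$ consists of two linearly independent forms.

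Let $\Psi$ be an integral lift of $g_v\circ\psi\circ(g'_v)^{-1}$ with $\tilde\Psi\neq0$. The ratio of the components of $\tilde\Phi$ is nonconstant, so $\tilde\Psi\circ\tilde\Phi\neq0$. By the choice of $g_v$, it follows that $\tilde\Psi\circ\tilde\Phi$ has no nontrivial zero. Hence $\tilde\Phi$ has none. Thus $\tilde\Phi$ induces a surjective map of $\p_1$ over the residue field, and $\tilde\Psi$ has no nontrivial zero either.
\end{proof}

\section{A lower bound at the places outside $S$}

In this section $Z=\{P_1,\dots,P_N\}\subset\p_1(K)$ and $N\geq40$. For vectors $\sigma_1,\dots,\sigma_N$ of a real Euclidean space, put
\[
E_v(\sigma)=\sum_{i<j}\langle\sigma_i,\sigma_j\rangle\,\delta_v(P_i,P_j).
\]
If the $\sigma_i$ are unit vectors with sum $0$, then \eqref{eq:pf} gives
\begin{equation}\label{eq:neutral}
\sum_vE_v(\sigma)=\sum_ih(P_i)\sum_{j\neq i}\langle\sigma_i,\sigma_j\rangle=-h(Z)\leq0 .
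\end{equation}
Our error terms are measured by
\[
\theta(N)=4s+6\log N=\sum_{v\in S}(4+6\eps_v\log N).
\]
If $N=x^2s^2$ with $x\geq40$, then $\log N\leq2s\log x\leq sx/5$ and $4s\leq sx/10$. Therefore
\begin{equation}\label{eq:num}
3\theta(N)<4\sqrt N\quad\text{and}\quad\frac N{8s}\geq5\sqrt N\qquad\text{for }N\geq1600s^2 .
\end{equation}

\begin{lemma}\label{lem:pos}
Fix any frame and any place $v$, and let $\tau_i=\max_{j\neq i}\delta_v(P_i,P_j)$.
\begin{enumerate}
\item[(a)] We have $\sum_i\tau_i\leq7H(Z)$.
\item[(b)] If all $\sigma_i$ have length at most $1$, then $E_v(\sigma)\geq-(4+6\eps_v\log N)H(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho_{ij}=\rho_v(g_vP_i,g_vP_j)$.

(a) It suffices to choose for each $i$ a nearest neighbour $j(i)\neq i$, in such a way that no index is chosen more than six times. Indeed, $\tau_i\leq h(P_i)+h(P_{j(i)})$.

If $v$ is finite, any two balls are nested or disjoint. So $Z$ can be ordered in such a way that every ball meets it in an interval. Every point then has a nearest neighbour adjacent to it in this order, and no index need be chosen more than twice.

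If $v$ is archimedean, any choice works. For if $j(i)=j(i')=j$ with $i\neq i'$, then in the spherical triangle on these three points the side opposite to the vertex $j$ is a longest side. The angle at that vertex is therefore at least $\pi/3$.

(b) Let $v$ be finite. For $t>0$, the relation $\delta_v\geq t$ is an equivalence relation on $Z$. For each class $B$, expanding $\|\sum_{i\in B}\sigma_i\|^2\geq0$ gives $2\sum_{i<j\in B}\langle\sigma_i,\sigma_j\rangle\geq-|B|$. The classes with at least two elements contain exactly the points with $\tau_i\geq t$. Summing over these classes and integrating over $t$, we get $2E_v(\sigma)\geq-\sum_i\tau_i$, and (a) applies.

Let $v$ be archimedean, and put $c_{ij}=1-\rho_{ij}^2$. The matrix $(c_{ij})$ is positive semidefinite by \eqref{eq:sphere}, and $-\log\rho_{ij}=\sum_{k\geq1}c_{ij}^k/(2k)$ for $i\neq j$. Set
\[
k_i=\frac N{\min_{j\neq i}\rho_{ij}^2},\qquad
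\mu_{ij}=\sum_{1\leq k\leq\min\{k_i,k_j\}}\frac{c_{ij}^k}{2k}.
\]
Each matrix $(c_{ij}^k\mathbf 1_{k\leq k_i}\mathbf 1_{k\leq k_j})$ is positive semidefinite by the Schur product theorem. Hence $\sum_{i,j}\mu_{ij}\langle\sigma_i,\sigma_j\rangle\geq0$. On the diagonal,
\[
\mu_{ii}\leq\tfrac12(1+\log k_i)=\tfrac12(1+\log N)+\tau_i/n_v .
\]
For $i\neq j$,
\[
0\leq-\log\rho_{ij}-\mu_{ij}\leq\frac1{2\min\{k_i,k_j\}\rho_{ij}^2}\leq\frac1{2N}.
\]
It follows that
\[
2E_v(\sigma)\geq-\sum_i\tau_i-n_v\bigl(N+\tfrac12N\log N\bigr)\geq-7H(Z)-2n_vN\log N .
\]
Finally, $N\leq6H(Z)$ by Lemma~\ref{lem:height}.
\end{proof}

\begin{lemma}\label{lem:bal}
Let $N\geq144$. For every place $v$, one can choose $g_v$ and unit vectors $\sigma_1,\dots,\sigma_N\in\RR^3$ with sum $0$ such that $E_v(\sigma)\geq E_v(Z)/6$.
\end{lemma}

\begin{proof}
Let $v$ be finite. Take an affine coordinate in which $\infty\notin Z$, and a closed disc of least radius containing more than $N/2$ points of $Z$. Let $g_v$ carry this disc to the unit disc. Then every residue class contains at most $N/2$ of the points $g_vP_i$. So the sizes $N_1,\dots,N_r$ of the occupied classes are the side lengths of a closed, possibly degenerate, plane polygon. That is, there are unit vectors $e_k$ with $\sum_kN_ke_k=0$. Put $\sigma_i=e_k$ on the $k$-th class. Since $\delta_v$ vanishes between different classes, $E_v(\sigma)=E_v(Z)$.

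Let $v$ be archimedean. There is $c>0$ such that every $\gamma\in\SL_2(\CC)$ satisfies $\|\gamma P_i\|\geq c/\|\gamma\|$ for all $i$, and $\|\gamma P_i\|\geq c\|\gamma\|$ for all $i$ with at most one exception. The latter holds because any two of the $P_i$ form a basis of $\CC^2$. So $\sum_i\log\|\gamma P_i\|$ attains its minimum, say at $g_v$. Let $\sigma_i$ be the point of the sphere corresponding to $g_vP_i$. Differentiating along the paths $\exp(tA_k)g_v$ gives $\sum_i\sigma_i=0$.

Put $t_{ij}=\langle\sigma_i,\sigma_j\rangle$ and $\ell(t)=\frac12\log\frac2{1-t}$, so that $\delta_v(P_i,P_j)=n_v\ell(t_{ij})$. On $[-1,1)$ we have $\ell'\geq\frac14$, and hence
\[
(t-\tfrac16)\,\ell(t)\geq w(t):=\ell(\tfrac16)(t-\tfrac16)+\tfrac14(t-\tfrac16)^2 .
\]
Now $\sum_{i,j}t_{ij}=0$. Also $\sum_{i,j}t_{ij}^2\geq N^2/3$, because the symmetric matrix $(t_{ij})$ has trace $N$ and rank at most $3$. Since $\ell(\frac16)<\frac12$ and $w(1)<1$,
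\[
\sum_{i\neq j}w(t_{ij})\geq N^2\Bigl(-\frac1{12}+\frac1{12}+\frac1{144}\Bigr)-N\geq0 .
\]
Thus $\sum_{i\neq j}(t_{ij}-\frac16)\ell(t_{ij})\geq0$, which is the claim.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $N\geq144$. Any frame can be changed at the places of $S$ so that
\[
G(Z)\geq\Bigl(\frac N{8s}-\theta(N)\Bigr)H(Z).
\]
\end{proposition}

\begin{proof}
Choose $g_v$ by Lemma~\ref{lem:bal} for every $v\in S$, and put $T=G(Z)+\theta(N)H(Z)$. Fix $v\in S$ and let $\sigma$ be the vectors provided by that lemma at $v$. In \eqref{eq:neutral}, the places outside $S$ contribute at least $-G(Z)$. The places of $S\setminus\{v\}$ contribute at least $-\theta(N)H(Z)$, by Lemma~\ref{lem:pos}(b). Hence $E_v(Z)\leq6E_v(\sigma)\leq6T$. By Lemma~\ref{lem:height} and \eqref{eq:total},
\[
\tfrac78NH(Z)\leq(N-3)H(Z)\leq(N-1)h(Z)\leq G(Z)+6sT\leq7sT .\qedhere
\]
\end{proof}

\begin{cor}\label{cor:bip}
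Let $A,B\subset\p_1(K)$ be disjoint. Suppose that, in some frame, $\eta(P,Q)=0$ for all $P\in A$ and $Q\in B$. Then $\min\{|A|,|B|\}<800s^2$.
\end{cor}

\begin{proof}
Otherwise we may assume that $|A|=|B|=800s^2$. Let $Z=A\cup B$ and change the frame as in Proposition~\ref{prop:lower}. Take $\sigma=1$ on $A$ and $\sigma=-1$ on $B$. Then $E_v(\sigma)=E_v(Z)$ for $v\notin S$, so \eqref{eq:neutral} and Lemma~\ref{lem:pos}(b) give $G(Z)\leq\theta(N)H(Z)$. As $H(Z)>0$, we get $N/(8s)\leq2\theta(N)$, contrary to \eqref{eq:num}.
\end{proof}

\section{Interpolation determinants}

Let $\phi$ be a nonconstant rational map over $K$. Let $V_{a,b}$ be the $ab$-dimensional space of bihomogeneous forms $F(x,y)$ over $K$ that have degree $a-1$ in $x=(x_0,x_1)$ and degree $b-1$ in $y=(y_0,y_1)$. A point $P\in\p_1(K)$ defines, up to a scalar, the functional $F\mapsto F(P,\phi(P))$ on $V_{a,b}$. A set of $ab$ points is an \emph{$(a,b)$-basis} for $\phi$ if its functionals form a basis of the dual space.

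\begin{lemma}\label{lem:basis}
\begin{enumerate}
\item[(a)] If $a\leq d=\deg\phi$, then every set of at least $a+(b-1)d$ points of $\p_1(K)$ contains an $(a,b)$-basis.
\item[(b)] If $X$ contains an $(a,b)$-basis, then every subset of $X$ with at most $a$ points extends to an $(a,b)$-basis in $X$.
\item[(c)] An $(a,b)$-basis has at most $a$ points in each fibre of $\phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The graph of $\phi$ is defined by an irreducible form of degree $d$ in $x$, which divides no nonzero $F\in V_{a,b}$. So $F$ restricts to a nonzero form of degree $a-1+(b-1)d$ on the graph, and cannot vanish at all the given points. Their functionals therefore span the dual space.

(b) Given at most $a$ points, some form of degree $a-1$ in $x$ vanishes at all of them except a prescribed one, $P$. Multiply it by a form of degree $b-1$ in $y$ that is nonzero at $\phi(P)$. This shows that their functionals are independent.

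(c) The functionals of points with image $R$ factor through the map $F\mapsto F(\cdot,R)$, whose target has dimension $a$.
\end{proof}

Given frames $(g,g')$, we say that $\phi$ is \emph{isometric} on a set $X$ if $\delta'_v(\phi(P),\phi(Q))=\delta_v(P,Q)$ for all $P,Q\in X$ and all $v\notin S$. In that case $\phi$ is injective on $X$.

\begin{proposition}\label{prop:upper}
Let $(g,g')$ be adapted to $\phi$, and let $Z$ be an $(a,b)$-basis with $N=ab\geq40$.
\begin{enumerate}
\item[(a)] If $a\geq b\geq2$, then $G(Z)\leq b\sum_{P\in Z}h'(\phi(P))+2\theta(N)H(Z)$.
\item[(b)] If $b\geq a\geq2$ and $\phi$ is isometric on $Z$, then $G(Z)\leq a\,h(Z)+2\theta(N)H'(\phi(Z))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose coordinates in $K$ for the points $P_i$ of $Z$ and for $Q_i=\phi(P_i)$. Let $\Delta\in K^*$ be the determinant whose $i$-th row lists the monomials of $V_{a,b}$ evaluated at $(P_i,Q_i)$. Let $\Delta_v$ be the same determinant, formed with vectors $u_i,u'_i$ of norm $1$ proportional to $g_vP_i$ and $g'_vQ_i$. Put $D_v=-n_v\log|\Delta_v|_v$. The group $\SL_2\times\SL_2$ acts on $V_{a,b}$ with determinant $1$, so
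\[
|\Delta|_v=|\Delta_v|_v\prod_i\|g_vP_i\|_v^{a-1}\|g'_vQ_i\|_v^{b-1}.
\]
By the product formula,
\begin{equation}\label{eq:detsum}
\sum_vD_v=(a-1)h(Z)+(b-1)\sum_ih'(Q_i).
\end{equation}

\emph{Places outside $S$.} We may take $u'_i=\Phi(u_i)$, where $\Phi$ exhibits the good reduction of $g'_v\circ\phi\circ g_v^{-1}$. Then $\Delta_v$ is the value at $(u_1,\dots,u_N)$ of a polynomial with integral coefficients, which vanishes whenever two of its vector arguments are proportional. This polynomial is divisible by $\prod_{i<j}(u_i\wedge u_j)$, and the quotient has integral coefficients by Gauss's lemma. Thus
\begin{equation}\label{eq:good}
D_v\geq E_v(Z)\qquad(v\notin S).
\end{equation}

\emph{Places in $S$.} Assume that $a\geq b\geq2$. Group the columns into $b$ blocks according to their monomial in $y$, and take the Laplace expansion along these blocks. It has at most $b^N$ terms, indexed by the ordered partitions of $Z$ into sets $Z_1,\dots,Z_b$ of size $a$. Up to sign, each term is the product of the homogeneous Vandermonde determinants of the $Z_l$ and of some coordinates of the $u'_i$. These coordinates have absolute value at most $1$. So for some partition, depending on $v$,
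\[
D_v\geq\sum_lE_v(Z_l)-\eps_vN\log b .
\]
Let $e_1,\dots,e_b$ be unit vectors with pairwise inner products $-1/(b-1)$, and put $\sigma=e_l$ on $Z_l$. Then
\[
b\sum_lE_v(Z_l)=E_v(Z)+(b-1)E_v(\sigma).
\]
Since $b^2\leq N$, $b\leq2(b-1)$ and $N\leq6H(Z)$, we have $bN\log b\leq6(b-1)H(Z)\log N$. Lemma~\ref{lem:pos}(b) now gives
\begin{equation}\label{eq:bad}
bD_v\geq E_v(Z)-(b-1)(4+12\eps_v\log N)H(Z)\qquad(v\in S).
\end{equation}

Multiply \eqref{eq:good} by $b$, and sum it and \eqref{eq:bad} over all places. By \eqref{eq:total},
\[
b\sum_vD_v\geq(N-1)h(Z)+(b-1)\bigl(G(Z)-2\theta(N)H(Z)\bigr).
\]
Compare this with \eqref{eq:detsum}. We have $b(a-1)h(Z)\leq(N-1)h(Z)$ because $h(Z)\geq0$, so dividing by $b-1$ proves (a).

For (b), note that $E_v(Z)=E'_v(\phi(Z))$ for $v\notin S$. So \eqref{eq:good} reads $D_v\geq E'_v(\phi(Z))$, and $G(Z)=G'(\phi(Z))$. The rest of the argument does not involve $\phi$. It applies to the $N$ distinct points $Q_i$, with the roles of $x$ and $y$ exchanged.
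\end{proof}

\section{Proof of the Isometry Lemma}\label{sec:iso}

We prove the lemma under a more general hypothesis: there is a pair of frames $(g,g')$, adapted to $\phi$, for which $\phi$ is isometric on $X$. The statement in the introduction is the case of trivial frames.

\begin{proof}[Proof of the Isometry Lemma]
Put $M=800s^2$. We first show that $X$ contains no $(a,b)$-basis with $a,b\geq2$ and $N=ab\geq2M$. Suppose that $Z$ is one. Change $g$ and $g'$ at the places of $S$ by applying Proposition~\ref{prop:lower} to $Z$ and to $\phi(Z)$, respectively. Let $H=\max\{H(Z),H'(\phi(Z))\}$. Since $G(Z)=G'(\phi(Z))$ and $\min\{a,b\}\leq\sqrt N$, Propositions~\ref{prop:lower} and~\ref{prop:upper} give
\begin{equation}\label{eq:squeeze}
\Bigl(\frac N{8s}-\theta(N)\Bigr)H\leq G(Z)\leq\bigl(\sqrt N+2\theta(N)\bigr)H .
\end{equation}
As $H>0$ by Lemma~\ref{lem:height}, this contradicts \eqref{eq:num}.

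In particular $X$ contains no $(M,2)$-basis. So some nonzero $F\in V_{M,2}$ vanishes at $(P,\phi(P))$ for all $P\in X$. Write
\[
F(x,y)=C(x)\bigl(F_1(x)y_0-F_0(x)y_1\bigr),
\]
where $F_0,F_1$ are coprime forms of degree $r\leq M-1$, and let $\chi=[F_0:F_1]$. The set $X_0=\{P\in X:\phi(P)=\chi(P)\}$ omits at most $\deg C=M-1-r$ points of $X$.

If $r=0$, then $|X_0|\leq1$ by injectivity, and $|X|\leq M$. If $r=1$, we are in the second case of the lemma. Then $|X_0|\leq d+1$ because $\phi\neq\chi$, so $|X|<d+M$.

Finally let $r\geq2$, and put $b=\lceil2M/r\rceil\geq2$. If $|X_0|\geq rb$, then $X_0$ contains an $(r,b)$-basis for $\chi$, by Lemma~\ref{lem:basis}(a). This is also an $(r,b)$-basis for $\phi$, which we have excluded. Hence $|X_0|<rb<2M+r$, and $|X|<3M$.
\end{proof}

\section{Heights of preperiodic points}

A map need not be isometric on its preperiodic points. To apply Proposition~\ref{prop:upper}(a) to them, we must rule out that many points are sent to a few points of very large height. That is the purpose of this section.

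\begin{proposition}\label{prop:uniform}
Let $m=10^4s$. Let $f$ be a rational map over $K$ of degree $d\geq2m$, and let $g$ be a frame such that $(g,g)$ is adapted to $f$. Suppose that $X=\PrePer(f,K)$ has at least $d+2m+800s^2$ points. Then $H(U)\leq32H(L)$ for any two subsets $U,L\subset X$ of size $m$.
\end{proposition}

\begin{proof}
The set $X$ is finite and $f(X)\subset X$. We may assume that $U$ consists of $m$ points with the largest values of $|h|$, that $L$ consists of $m$ points with the smallest, and that $U\cap L=\emptyset$. Put $\Sigma=H(U)>0$. Every $Y\subset X$ satisfies $H(Y)\leq\max\{1,|Y|/m\}\Sigma$. In particular $\eta(P,Q)\leq\Sigma$ for distinct $P,Q\in X$. Moreover $|h|\leq\Sigma/m$ on $X\setminus U$. So if no point occurs more than $k$ times in a list $R_1,\dots,R_n\in X$, then
\begin{equation}\label{eq:mult}
\sum_i|h(R_i)|\leq(k+n/m)\Sigma .
\end{equation}
Suppose, for a contradiction, that $H(L)<\Sigma/32$. Write $\theta=\theta(4m)$, and note that $\theta\leq68s$.

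\medskip\noindent\textbf{Step 1: a point of large height with many preimages.}
By Lemma~\ref{lem:basis}(a) and (b), the set $U\cup L$ extends to a $(2m,2)$-basis $W\subset X$. On $U\cup L$ take $\sigma=\frac14$ on $U$ and $\sigma=-1$ on $L$. By \eqref{eq:pf} and Lemma~\ref{lem:height},
\begin{align*}
\sum_vE_v(\sigma)&=\frac{m-1}{16}h(U)+(m-1)h(L)-\frac m4\bigl(h(U)+h(L)\bigr)\\
&\leq-\frac3{16}(m-2)\Sigma+\frac m{32}\Sigma .
\end{align*}
The places outside $S$ contribute at least $-G(W)/4$ to the left side. Those in $S$ contribute at least $-2\theta\Sigma$, by Lemma~\ref{lem:pos}(b). Hence $G(W)\geq(\frac58m-\frac32-8\theta)\Sigma$. Since $H(W)\leq4\Sigma$, Proposition~\ref{prop:upper}(a) gives
\[
\sum_{P\in W}h(f(P))\geq\Bigl(\frac5{16}m-\frac34-8\theta\Bigr)\Sigma\geq\frac m4\Sigma .
\]
By \eqref{eq:mult}, the images with at most $m/8$ preimages in $W$ contribute at most $(m/8+4)\Sigma$ to this sum. The other terms number at most $4m$ and add up to at least $m\Sigma/10$. So there is a point $R\in X$ with more than $m/8$ preimages in $X$ and with $h(R)\geq\Sigma/40$.

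Let $B\subset X\setminus\{R\}$ be any set with $m/8\leq|B|\leq m$. Lemma~\ref{lem:pos}(a), applied to $B\cup\{R\}$, gives $\sum_{P\in B}\delta_v(P,R)\leq14\Sigma$ for each $v$. Since $h(B)\geq0$, we deduce from \eqref{eq:pf} that
\begin{equation}\label{eq:R}
\sum_{P\in B}\eta(P,R)\geq\Bigl(\frac{|B|}{40}-14s\Bigr)\Sigma .
\end{equation}

\noindent\textbf{Step 2: the point $R$ is fixed.}
Suppose that $f(R)\neq R$, and let $B\subset X$ consist of $m/8$ preimages of $R$. Then $R\notin B$. By Lemma~\ref{lem:fibre}, the left side of \eqref{eq:R} is at most $\eta(f(R),R)\leq\Sigma$. This gives $m/320\leq14s+1$, which is false. So $f(R)=R$.

\medskip\noindent\textbf{Step 3: the contradiction.}
Let $X_1$ be the set of preimages of $R$ in $X\setminus\{R\}$, and let $X_2$ be the set of fixed points in $X\setminus\{R\}$. These sets are disjoint, and each has at most $d$ points. For $P\in X_1$, $Q\in X_2$ and $v\notin S$, Lemma~\ref{lem:fibre} gives
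\[
\delta_v(Q,P)+\delta_v(Q,R)\leq\delta_v(f(Q),R)=\delta_v(Q,R).
\]
So $\eta(P,Q)=0$; this is a case of the integrality between tail points and periodic points found in \cite{CV,T}. By Corollary~\ref{cor:bip}, $|X_1\cup X_2\cup\{R\}|\leq d+800s^2$. Hence there is a set $B\subset X\setminus\{R\}$ of $m$ points $P$ with $f(P)\notin\{P,R\}$.

Partition $B$ into fibres of $f$. By Lemma~\ref{lem:fibre}, the fibre over a point $R'$ contributes at most $\eta(R,R')\leq\Sigma$ to the left side of \eqref{eq:R}. So the fibres with more than $\sqrt m$ points contribute at most $\sqrt m\,\Sigma$ in total.

For the other fibres we argue differently. For $v\notin S$ we have $\delta_v(f(P),R)\geq\delta_v(P,R)$, so the ultrametric inequality gives $\delta_v(P,f(P))\geq\delta_v(P,R)$. Thus $\eta(P,R)\leq h(P)+h(f(P))$ for $P\in B$. By \eqref{eq:mult}, the fibres with at most $\sqrt m$ points contribute at most $\Sigma+(\sqrt m+1)\Sigma$.

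Now \eqref{eq:R} yields $m/40\leq14s+2\sqrt m+2$, that is, $250s\leq14s+200\sqrt s+2$. This is false for all $s\geq1$.
\end{proof}

\section{Proofs of the main theorems and the corollary}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
Put $f=\psi\circ\phi$ and take the frames of Lemma~\ref{lem:factor}. Let $P,Q\in\Per(f,K)$, and let $n\geq1$ be such that $f^n$ fixes both. For $v\notin S$, Lemma~\ref{lem:fibre} with $k=1$ gives
\[
\delta_v(P,Q)\leq\delta'_v(\phi(P),\phi(Q))\leq\delta_v(f(P),f(Q))\leq\delta_v(f^n(P),f^n(Q))=\delta_v(P,Q).
\]
So $\phi$ is isometric on $\Per(f,K)$. We conclude by the Isometry Lemma, in the form proved in Section~\ref{sec:iso}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:semigroup}]
Fix $i$ and write the composition as $f=\alpha\circ\phi_i\circ\beta$, where $\alpha$ and $\beta$ may be the identity. Since $f$ is injective on $\Per(f,K)$, so is $\beta$. Moreover $\beta$ maps $\Per(f,K)$ into $\Per(\beta\circ\alpha\circ\phi_i,K)$. Good reduction is preserved by composition, so Theorem~\ref{thm:per} applies with $\phi=\phi_i$ and $\psi=\beta\circ\alpha$.
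\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:preper}]
Put $X=\PrePer(f,K)$, $m=10^4s$ and $M=2m$. We claim that
\begin{equation}\label{eq:claim}
|X|<d+M^2\qquad\text{if }d\geq M .
\end{equation}
This suffices. Indeed, if $d<M$, then some iterate of $f$ has degree in $[M,M^2)$. That iterate has the same preperiodic points, and has potentially good reduction outside $S$. Thus $|X|<2M^2<10^9s^2$.

Suppose that $d\geq M$ and $|X|\geq d+M^2$. Let $(a,b)=(M^2,2)$ if $d\geq M^2$, and $(a,b)=(d,\lceil M^2/d\rceil)$ otherwise. In both cases
\[
d\geq a\geq b\geq2,\qquad N=ab\geq M^2,\qquad a+(b-1)d\leq d+M^2 .
\]
By Lemma~\ref{lem:basis}(a), $X$ contains an $(a,b)$-basis $Z$. Choose a frame $g$ such that $(g,g)$ is adapted to $f$, and change it at the places of $S$ so that Proposition~\ref{prop:lower} holds for $Z$.

Let $\Sigma$ be the largest value of $H$ on subsets of $X$ of size $m$. Some subset $L\subset Z$ of size $m$ has $H(L)\leq mH(Z)/N$. Since $M^2\geq2m+800s^2$, Proposition~\ref{prop:uniform} gives $\Sigma\leq32mH(Z)/N$. By Lemma~\ref{lem:basis}(c) and \eqref{eq:mult},
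\[
b\sum_{P\in Z}h(f(P))\leq b\Bigl(a+\frac Nm\Bigr)\Sigma\leq32(m+b)H(Z)\leq48\sqrt N\,H(Z).
\]
Propositions~\ref{prop:lower} and~\ref{prop:upper}(a), together with \eqref{eq:num}, now give
\[
\frac N{8s}\leq48\sqrt N+3\theta(N)<52\sqrt N .
\]
So $\sqrt N<416s$, which contradicts $\sqrt N\geq M$. This proves \eqref{eq:claim}.
\end{proof}

\section{Lower bounds and function fields}\label{sec:ex}

In this section $K$ may be any global field, $S$ is a nonempty finite set of places including the archimedean ones, and $\OS$ is the ring of $S$-integers.

\begin{lemma}\label{lem:sums}
Suppose that $K$ has characteristic different from $2$. Let $A\subset\OS\setminus\{0\}$ be a nonempty finite set such that $\alpha+\beta\in\OS^*$ for all distinct $\alpha,\beta\in A$. Then there is a nonconstant monic polynomial $\psi$ over $\OS$ with $\psi(\alpha^2)=\alpha$ for all $\alpha\in A$. In particular, $\phi(x)=x^2$ and $\psi$ have good reduction outside $S$, and $\psi\circ\phi$ fixes every point of $A$.
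\end{lemma}

\begin{proof}
Write $\prod_{\beta\in A}(x-\beta)=F_0(x^2)+xF_1(x^2)$. Evaluating at $\pm\alpha$, for $\alpha\in A$, shows that
\[
u_\alpha:=F_1(\alpha^2)=\pm\prod_{\beta\neq\alpha}(\alpha+\beta)\in\OS^*,\qquad \alpha=-F_0(\alpha^2)/u_\alpha .
\]
Define $T\in\OS[z]$ by $1-zT(z)=\prod_\alpha(1-z/u_\alpha)$, so that $T(u_\alpha)=1/u_\alpha$. For large $k$ we may take
\[
\psi(y)=y^k\prod_{\alpha\in A}(y-\alpha^2)-F_0(y)\,T(F_1(y)).\qedhere
\]
\end{proof}

\begin{example}
Let $A$ be a set of $n$ positive integers, and suppose that exactly $r$ primes divide some sum of two distinct elements of $A$. Lemma~\ref{lem:sums} gives an instance of Theorem~\ref{thm:per} over $\QQ$ with $d_\phi=2$, $s=r+1$ and at least $n$ fixed points. So a bound $d_\phi+\lambda(s)$ in Theorem~\ref{thm:per} implies $n\leq2+\lambda(r+1)$. This is the link with the Erd\H{o}s--Tur\'an problem. Taking $A=\{1,\dots,n\}$, the prime number theorem gives examples with $(\frac12+o(1))s\log s$ fixed points.
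\end{example}

\begin{example}
The map
\[
f(x)=x+\prod_{i=1}^n\frac{x-i}{x+i}
\]
has degree $d=n+1$. Its numerator is monic of degree $d$, and takes the value $\pm\prod_j(i+j)$ at the pole $-i$. So $f$ has good reduction at every prime greater than $2n$. The points $\pm1,\dots,\pm n,\infty$ are preperiodic. With $s=\pi(2n)+1$ we obtain
\[
|\PrePer(f,\QQ)|\geq d+n=d+(\tfrac12+o(1))s\log s .
\]
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:ff}]
Normalize the absolute values of $K$ so that the product formula holds with $n_v=1$. All $\eps_v$ are now zero, so $\theta(N)$ is still an upper bound for $\sum_{v\in S}(4+6\eps_v\log N)$. The only ingredient in the proof of Theorem~\ref{thm:per} that fails is the inequality $H(Z)\geq N/6$. It was used to absorb archimedean terms, which are now absent, and to ensure that $H>0$ in \eqref{eq:squeeze}.

To ensure this here, take four periodic points with nonconstant cross-ratio. They have distinct images under $\phi$, and $\max\{a,b\}\geq4$ in \eqref{eq:squeeze}. The argument of Lemma~\ref{lem:basis}(b), applied in $x$ or in $y$, shows that their functionals are independent. So if $\Per(\psi\circ\phi,K)$ contains an $(a,b)$-basis, it contains one, $Z$, that includes these four points. If $H(Z)$ were zero, then by \eqref{eq:pf} every $\delta_v$ would vanish on pairs of distinct points of $Z$. The cross-ratio would then have absolute value $1$ at every place, and would be constant. Hence $H>0$, and the bound follows.

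For the example, let $K=\FF_q(t)$ and let $S$ consist of the $q+1$ places of degree $1$. Let $A$ contain exactly one element of each pair $\pm\alpha$ of nonzero polynomials of degree at most $1$. The sum of two distinct elements of $A$ is a nonzero polynomial of degree at most $1$, and hence an $S$-unit. Lemma~\ref{lem:sums} provides $(q^2-1)/2=s(s-2)/2$ fixed points. For $q\geq5$ this number exceeds $|\p_1(\FF_q)|$, so some four of them have nonconstant cross-ratio.
\end{proof}

\end{document}
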